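\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{remark}{{\it Remark}}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\lem}{\lambda_{\rm em}}
\newcommand{\nE}{\mathsf{E}}
\newcommand{\nL}{\mathsf{L}}
\newcommand{\nD}{\mathsf{D}}
\newcommand{\nS}{\mathsf{S}}
\newcommand{\nN}{\mathsf{N}}
\newcommand{\nF}{\mathsf{F}}
\newcommand{\nG}{\mathsf{G}}
\newcommand{\nV}{\mathsf{V}}

\title{The zero-electron-mass limit of the undamped two-fluid
Euler-Maxwell equations, globally in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-fluid Euler-Maxwell equations in $\R^3$ without
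relaxation or viscosity. We prove that small irrotational
perturbations of the constant state give global classical solutions
under a smallness condition that depends neither on the
electron-to-ion mass ratio nor on the speed of light. The data may be
ill-prepared: ion-acoustic, Langmuir and light waves can all be present
with amplitudes independent of these parameters. As the mass ratio
tends to zero, the ion density and velocity converge, uniformly for all
$t\geq0$ and at an algebraic rate, to the solution of the Euler-Poisson
equations for ions. The main point is to treat the ion wave as a slowly
moving and slowly decaying potential for the electron waves. This is
done with local energy estimates and a normal form at the plasma
frequency.
\end{abstract}

\begin{keywords}
Euler-Maxwell equations, classical solutions, zero-electron-mass limit,
non-relativistic limit, local energy decay
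\end{keywords}

\begin{AMS}
35L45, 35Q35, 35B25, 76X05
\end{AMS}

\pagestyle{myheadings}\thispagestyle{plain}
\markboth{Two-fluid Euler-Maxwell equations}{Zero-electron-mass limit}

\section{Introduction and main results}
The basic fluid description of a plasma couples the Euler equations for
electrons and ions to Maxwell's equations. It contains small
parameters, and the models used in practice are obtained by setting
them to zero. A global existence theorem can justify these models only
if its smallness condition survives in the limit. When a relaxation
term is present, dissipation provides such uniform theorems. Here we
prove one for the conservative system.

We take quadratic pressure laws, as in \cite{GIP}. In the time scale of
the ions the equations are
\begin{equation}\label{EM}
\left\{\begin{array}{l}
\partial_tn_e+\dv(n_eu_e)=0,\qquad \partial_tn_i+\dv(n_iu_i)=0,\\
\mu^2(\partial_tu_e+u_e\cdot\nabla u_e)+\nabla n_e=-(E+\mu\varepsilon\,u_e\times B),\\
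\partial_tu_i+u_i\cdot\nabla u_i+\theta\nabla n_i=E+\mu\varepsilon\,u_i\times B,\\
\mu\varepsilon\,\partial_tE-\nabla\times B=\mu\varepsilon(n_eu_e-n_iu_i),\qquad
\mu\varepsilon\,\partial_tB+\nabla\times E=0,
\end{array}\right.
\end{equation}
for $(t,x)\in[0,\infty)\times\R^3$. The unknowns are the densities
$n_e,n_i$, the velocities $u_e,u_i$ and the fields $E,B$. The constant
$\mu^2$ is the electron-to-ion mass ratio, $\varepsilon$ is the ratio
of the electron sound speed to the speed of light, and $\theta>0$ is
the ratio of ion to electron temperature. Thus ion sound, electron
sound and light travel at speeds of order $1$, $1/\mu$ and
$1/(\mu\varepsilon)$. We impose Gauss' law and the generalized
irrotationality condition,
\begin{equation}\label{con}
\dv E=n_i-n_e,\qquad \mu\nabla\times u_e=\varepsilon B,\qquad
\nabla\times u_i=-\mu\varepsilon B .
\end{equation}
These are propagated by the flow and imply $\dv B=0$. The perturbation
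is measured in the energy variables
$$W=(n_e-1,\ \mu u_e,\ n_i-1,\ u_i,\ E,\ B).$$

\subsection{Singular limit analysis}
We first describe the limits formally. When $\mu\to0$, the electrons
lose their inertia and the magnetic forces disappear, so that
$E=-\nabla\phi$ and $n_e=1+\phi$. Writing $n_i=1+\rho^0$ and
$u_i=u^0$, one obtains the Euler-Poisson equations for ions,
\begin{equation}\label{ion}
\left\{\begin{array}{l}
\partial_t\rho^0+\dv((1+\rho^0)u^0)=0,\\
\partial_tu^0+u^0\cdot\nabla u^0+\theta\nabla\rho^0=-\nabla\phi,\qquad
\phi-\Delta\phi=\rho^0 .
\end{array}\right.
\end{equation}
The limit is singular. In the electron time $s=t/\mu$, the variables
$(n_e,\mu u_e,E,B)$ solve the one-fluid Euler-Maxwell equations without
relaxation, with the doping profile replaced by the slowly moving
density $n_i$ and with a small ion current. Ill-prepared data therefore
produce oscillations of frequency at least $1/\mu$, with $u_e$ of size
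$1/\mu$.

When $\varepsilon\to0$ with $\mu$ fixed, one obtains the two-fluid
Euler-Poisson equations: the first four equations of (\ref{EM}) without
magnetic forces, together with
\begin{equation}\label{EP}
\dv E=n_i-n_e,\qquad \nabla\times E=0 .
\end{equation}

\subsection{Main results}
For the equations with relaxation, global small solutions were
constructed in \cite{Du,PWG,UWK,X}. Xu \cite{X} considered the
relaxation time and the speed of light as independent singular
parameters, and proposed the study of other limits with several
parameters. Later results of this kind include \cite{CPSX,PL}. They all
use the damping. Without it, the non-relativistic limit was justified
on bounded time intervals by Peng and Wang \cite{PW}. The ion equations
were derived from the two-fluid Euler-Poisson equations, also on
bounded time intervals, by Grenier, Guo, Pausader and Suzuki
\cite{GGPS}.

Global solutions of the undamped models come from dispersion. They were
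found by Guo \cite{Gu} and by Guo and Pausader \cite{GP} for the
electron and the ion Euler-Poisson equations, and by Germain and
Masmoudi \cite{GM} and Ionescu and Pausader \cite{IP} for the one-fluid
Euler-Maxwell equations. The closest result to ours is the theorem of
Guo, Ionescu and Pausader \cite{GIP} for (\ref{EM}). In our notation it
assumes $\mu^2\leq10^{-3}$, $10^{-2}\leq\theta\leq1$ and
$\varepsilon^2\leq1/6$, and its smallness threshold depends on
$(\mu,\varepsilon,\theta)$. It therefore gives no information as
$\mu\to0$ or $\varepsilon\to0$. We remove the dependence on $\mu$ and
$\varepsilon$.

Let $Z$ stand for the fields $\partial_j$ and
$\Omega_{jk}=x_j\partial_k-x_k\partial_j$, acting on each component,
and set
$$\|f\|_{H_Z^m}=\sum_{|\alpha|\leq m}\|Z^\alpha f\|_{L^2},\qquad
\|f\|_{X^m}=\|(f,\nabla f)\|_{H_Z^m},\qquad \|f\|_{Y^m}=\|\jx f\|_{X^m}.$$
Throughout the paper $\theta>0$ and an integer $N\geq13$ are fixed, and
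$\mu_*=\min\{1,(4\theta)^{-1/2}\}$.

\begin{theorem}[\textbf{Uniform global existence}]\label{thm1}
There are $\delta_0,C>0$, depending only on $\theta$ and $N$, with the
following property. Let $0<\mu\leq\mu_*$ and $0<\varepsilon\leq1$, and
let the initial data satisfy (\ref{con}) and
$I_0:=\|W(0)\|_{Y^N}\leq\delta_0$. Then (\ref{EM})--(\ref{con}) has a
unique global solution $W\in\mathcal C([0,\infty);Y^N)$, with
$n_e,n_i\geq1/2$, and
\begin{align}
&\sup_{t\geq0}\|W(t)\|_{X^N}+\|(n_i-1,u_i)\|_{L^2(0,\infty;W^{1,\infty})}\leq CI_0,\label{main1}\\
&\big\|\big(n_e-1-(1-\Delta)^{-1}(n_i-1),\ \mu u_e\big)\big\|_{L^2(0,\infty;W^{1,\infty})}
\leq C\mu^{1/2}I_0 .\label{main2}
\end{align}
\end{theorem}

\begin{remark}\rm
No preparation of the data is required. For small Schwartz functions
$\rho_0,\psi_e,\psi_i,E_0,a$, the data $n_i=1+\rho_0$,
$n_e=n_i-\dv E_0$, $\mu u_e=\nabla\psi_e+\varepsilon a$,
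$u_i=\nabla\psi_i-\mu\varepsilon a$, $E=E_0$, $B=\nabla\times a$ are
admissible for all $(\mu,\varepsilon)$. Estimate (\ref{main2}) shows
that the relation $n_e=1+\phi$ is recovered although it fails at $t=0$.
\end{remark}

Let $\cQ=\nabla\Delta^{-1}\dv$ and $\cP=I-\cQ$.

\begin{theorem}[\textbf{Zero-electron-mass limit}]\label{thm2}
There is $\kappa>0$ such that, after decreasing $\delta_0$, the
following holds for the solution of Theorem \ref{thm1}. The equations
(\ref{ion}) with data $(n_i(0)-1,\cQ u_i(0))$ have a unique global
solution
$(\rho^0,u^0)\in\mathcal C([0,\infty);X^{N-1})\cap L^\infty(0,\infty;X^N)$,
and
\begin{align}
\|(n_i-1-\rho^0,\ u_i-u^0)(t)\|_{X^{N-1}}&\leq CI_0(\mu+\mu^2t),\qquad t\geq0,\label{lim1}\\
\sup_{t\geq0}\|(n_i-1-\rho^0,\ u_i-u^0)(t)\|_{W^{1,\infty}}&\leq CI_0\,\mu^{\kappa}.\label{lim2}
\end{align}
The constants $\kappa$ and $C$ depend only on $\theta$ and $N$.
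\end{theorem}

\begin{remark}\rm
To our knowledge this is the first derivation of the ion equations from
an undamped two-fluid model that holds for all times. Since
$\varepsilon\in(0,1]$ is arbitrary, it contains the combined
zero-electron-mass and non-relativistic limit. The term $\mu$ in
(\ref{lim1}) cannot be improved, because
$u_i-u^0=-\mu\cP(\mu u_e)$ at $t=0$. The term $\mu^2t$ comes from the
$O(\mu^2)$ correction to the ion-acoustic dispersion relation.
\end{remark}

The uniform bounds also give the limit at fixed mass ratio.

\begin{corollary}[\textbf{Non-relativistic limit}]\label{cor}
Fix $\mu$, and consider solutions as in Theorem \ref{thm1} for which
$(n_e,\cQ u_e,n_i,\cQ u_i)(0)$ is independent of $\varepsilon$. As
$\varepsilon\to0$, $(n_e,u_e,n_i,u_i,\cQ E)$ converges in
$\mathcal C([0,T];W^{1,\infty})$, for every $T>0$, to a global
classical solution of the two-fluid Euler-Poisson equations (\ref{EP})
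which satisfies (\ref{main1})--(\ref{main2}) with $I_0$ replaced by
$\delta_0$.
\end{corollary}

\begin{remark}\rm
We do not claim uniformity as $\theta\to0$, and the quadratic pressure
law of the electrons is used to make the relation between $n_e$ and
$\phi$ linear. Our data have $N$ angular derivatives, which are not
required in \cite{GIP}, but far fewer ordinary derivatives.
\end{remark}

Let us explain the proof. We combine local energy decay with rotation
fields, following Keel, Smith and Sogge \cite{KSS} and Metcalfe and
Sogge \cite{MS}. For wave equations this scheme loses a logarithm. Here
the radial curvature of the dispersion relations gains a small power of
$|x|$. This gain is the one behind the spherically averaged Strichartz
estimates used in \cite{GHN,GLNW}; rotations are used for a related
purpose in \cite{De}. It places all quadratic terms in $L^1L^2$.

The difficulty is the dependence on $\mu$. The electron current
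contains a product $Vv$, where $v$ is an electron wave and $V$ is the
part of the electron density that follows the ion wave. Since $V$ is
almost static in the electron time, the $L^1L^2$ norm of $Vv$ costs a
factor $\mu^{-1/2}$. We show instead that
$|V|\lesssim\jx^{-1-\beta}$ for all times, for a small $\beta>0$, and
treat $V$ as a potential. This suffices at frequencies $\gtrsim1$. At
low frequency Langmuir waves behave like Schr\"odinger waves, for which
such decay is far too weak. There we use that a nearly static potential
cannot change the time frequency of a wave, by means of a normal form
in the sense of Shatah \cite{Sh}.

Section \ref{sec2} contains the linear and bilinear estimates. In
Section \ref{sec3} we reformulate the equations, prove the uniform
\textit{a priori} estimate, and pass to the limits.

\textbf{Notations}. Constants in $\lesssim$ and $\approx$ depend only
on $\theta$ and $N$. We write $k=|\xi|$ and use the same letter for a
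symbol and its Fourier multiplier. For $K\in2^{\mathbf Z}$, $P_K$ is
the radial Littlewood-Paley projection on $K/2\leq k\leq2K$, and
$f_K=P_Kf$; $f_{\leq K}$ and $f_{>K}$ have the usual meaning. The norm
of $L^p_rL^2_S$ is the $L^2$ norm on the unit sphere followed by the
$L^p(r^2dr)$ norm.

\section{Tools}\label{sec2}
\subsection{Dispersion relations}
For $0\leq\mu\leq\mu_*$ define $p=p(k)>0$ by
\begin{equation}\label{disp}
k^2=\frac1{p^2-\theta}-\frac1{1-\mu^2p^2},\qquad
\theta<p^2\leq\frac{1+\theta}{1+\mu^2}.
\end{equation}
On this range $1-\mu^2p^2\geq3/8$, and the right side decreases from
$+\infty$ to $0$ with negative derivative. Set $\omega=(1+\mu^2)^{1/2}$
and
$$b=\frac1{1+k^2(1-\mu^2p^2)},\quad \lambda_i=kp,\quad
\lambda_e=(k^2+1+\mu^2b)^{1/2},\quad
\lem=\Big(\omega^2+\frac{k^2}{\varepsilon^2}\Big)^{1/2}.$$
From (\ref{disp}) one finds $b=(p^2-\theta)/(1-\mu^2p^2)$, and hence
\begin{equation}\label{id}
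\lambda_i^2=\theta k^2+1-b,\qquad \mu^2\lambda_i^2b=(k^2+1)b-1,\qquad
\lambda_e^2b=1+\mu^2(\theta k^2+1)b .
\end{equation}
At $\mu=0$ we have $b=b_0:=(1+k^2)^{-1}$ and $p^2=p_0^2:=\theta+b_0$.
For $\lambda\in\{\lambda_i,\lambda_e,\lem\}$ put
$$c_K=\lambda'(K),\qquad \varphi_K(r)=\frac{\lambda(Kr)}{Kc_K},\qquad
\Gamma_K=\left\{\begin{array}{ll}(K+K^{-1})^{1/4},&\lambda=\lambda_i,\lambda_e,\\
\lem(K)^{1/4},&\lambda=\lem.\end{array}\right.$$

\begin{lemma}\label{lem-disp}
{\rm(i)} $p$ and $b$ are smooth symbols of order $0$ and $-2$,
uniformly in $\mu$, and $p-p_0$, $b-b_0$ are $O(\mu^2)$ in these
classes. Moreover $\lambda_i'\approx1$,
$\lambda_e'\approx k/\langle k\rangle$,
$\lem'\gtrsim k/\langle k\rangle$ and $\lambda_e^2-\omega^2\approx k^2$.

{\rm(ii)} On $[1/4,4]$, $\varphi_K'\approx1$ and each derivative of
$\varphi_K'$ is uniformly bounded. There is $\beta_0\in(0,1/8]$,
depending only on $\theta$, such that for
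$\chi\in C_c^\infty(1/4,4)$,
\begin{equation}\label{vdc}
\sup_{y\in\R}\Big|\int e^{i(t\varphi_K(r)+yr)}\chi(r)\,dr\Big|
\lesssim_\chi\Gamma_K|t|^{-\beta_0}.
\end{equation}
\end{lemma}

\begin{proof}
By the implicit function theorem, $p$ and $b$ are analytic in
$(\mu^2,k^2)$, and in $(\mu^2,k^{-2})$ near $k=\infty$, where
$p^2=\theta+k^{-2}+O(k^{-4})$. This gives the symbol bounds. By
(\ref{id}), $\mu^2\lambda_i^2$ and $\lambda_e^2$ are the eigenvalues of
$$\begin{pmatrix}k^2+1&-\mu\\-\mu&\mu^2(\theta k^2+1)\end{pmatrix},$$
with eigenvectors $(\mu b,1)$ and $(1,-\mu b)$. Differentiating the
eigenvalues gives
$$\frac{d\lambda_i^2}{d(k^2)}=\frac{\theta+b^2}{1+\mu^2b^2}\approx1,\qquad
\frac{d\lambda_e^2}{d(k^2)}=\frac{1+\mu^4\theta b^2}{1+\mu^2b^2}\approx1 .$$
Since $\lambda_e(0)=\omega$ and $\lem$ is explicit, (i) and the first
statement of (ii) follow.

As $dp/d(k^2)<0$ at $k=0$, we have $|\lambda_i''|\approx k$ and
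$\lambda_e''\approx1$ for small $k$. For large $k$,
$\lambda_i=\sqrt\theta k+(2\sqrt\theta k)^{-1}+O(k^{-3})$ and
$\lambda_e=k+(2k)^{-1}+O(k^{-3})$, so both second derivatives are
$\approx k^{-3}$. Hence $|\varphi_K''|\gtrsim\Gamma_K^{-8}$ for small
and for large $K$. For $\lem$ this holds for all $K$, by direct
computation. On the remaining compact range of $k$, the functions
$\lambda_i''$ and $\lambda_e''$ are analytic and not identically zero
for each $\mu\in[0,\mu_*]$. By compactness,
$\sum_{2\leq l\leq l_0}|\lambda^{(l)}|\gtrsim1$ there for some $l_0$.
Van der Corput's lemma \cite{St}, combined with the trivial bound,
gives (\ref{vdc}) with $\beta_0=\min\{1/8,1/l_0\}$.
\end{proof}

\subsection{Function spaces}
We fix the small constants
$$\gamma=\frac{\beta_0}8,\quad \eta=\frac\gamma{400},\quad
\zeta=\frac\eta6,\quad \gamma_1=\frac{\zeta\gamma}4,\quad
\beta=\frac{\beta_0\gamma_1}3,\quad \delta=\frac{\zeta\beta}2 .$$
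For functions on $[0,T]\times\R^3$, with the time norm written first,
let
$$\|f\|_{\nE}=\|f\|_{L^\infty L^2},\quad
\|f\|_{\nL}=\|\jx^{-\frac12-\delta}f\|_{L^2L^2},\quad
\|f\|_{\nD}=\|\jx^{\frac12+\gamma}f\|_{L^2L^\infty},$$
$$\|f\|_{\nS}=\|f\|_{L^1L^2},\quad
\|f\|_{\nL^*}=\|\jx^{\frac12+\delta}f\|_{L^2L^2},\quad \nN=\nS+\nL^* .$$
For any norm $Y$ we write
$\|f\|_{Y,m}=\sum_{|\alpha|\leq m}\|Z^\alpha f\|_Y$. For
$m\in\{N-1,N\}$ set
\begin{align*}
\|f\|_{\nF_m}&=\|f\|_{\nL,m}+\sum_K\|f_K\|_{\nD,m-6},\qquad \nF=\nF_N,\\
\|f\|_{\nG}&=\|f\|_{\nF}+\sup_{K\leq1}K^{-\frac12-\eta}\|f_K\|_{\nL,N},\\
\|f\|_{\nV}&=\|f\|_{\nE,N}+\sum_K\|\jx^{1+\beta}f_K\|_{L^\infty L^\infty,N-6}
+\sup_{K\leq1}\frac{\|f_K\|_{\nE,N}}{K+\mu K^{1/2}} .
\end{align*}

We call a multiplier a \emph{Mikhlin operator} if its symbol satisfies
$|\partial^jm|\lesssim_jk^{-|j|}$ uniformly in all parameters. Such
operators are bounded on $\jx^aL^2$ for $|a|<3/2$, by the theory of
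$A_2$ weights \cite{St}. Composed with $P_K$, they are uniformly
bounded on $\jx^{-a}L^\infty$ for $0\leq a<3$. Their commutators with
$Z$ are again Mikhlin operators, and radial multipliers commute with
$Z$. Thus they are bounded on $X^m$, $Y^m$, $\nE$, $\nL$, $\nS$,
$\nL^*$, $\nF_m$, $\nG$ and $\nV$. We use this without comment.

\begin{lemma}\label{lem-bern}
For $K\leq1$ and $0\leq a\leq1$,
\begin{gather}
\|g_K\|_{L^2}\lesssim K^a\|\jx^ag\|_{L^2},\qquad
\|\jx^ag_K\|_{L^2}\lesssim K^{\frac32-a}\|\jx^ag\|_{L^1},\label{B}\\
\|\jx^{1-a}g_K\|_{L^\infty_rL^2_S}\lesssim K^{\frac12}\|\jx^{-a}g\|_{L^2},\qquad
\|\jx^ag_K\|_{L^2}\lesssim K^{\frac12}\|\jx^{a-1}g\|_{L^1_rL^2_S}.\label{Tr}
\end{gather}
\end{lemma}

\begin{proof}
The bounds (\ref{B}) follow from the inequalities of Hardy and Young.
Since $r^2\langle r\rangle^{-2a}$ is increasing, integration from $r$
to $\infty$ gives
$$r^2\langle r\rangle^{-2a}\|g_K(r\,\cdot)\|^2_{L^2_S}
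\leq2\|\jx^{-a}g_K\|_{L^2}\|\jx^{-a}\nabla g_K\|_{L^2}
\lesssim K\|\jx^{-a}g\|^2_{L^2}.$$
For $|x|\leq1$, Cauchy-Schwarz gives
$|g_K|\lesssim K^{3/2-a}\|\jx^{-a}g\|_{L^2}$. This proves the first
inequality of (\ref{Tr}), and the second is its dual.
\end{proof}

With $a=0$ and the embedding $H^2(S^2)\subset L^\infty(S^2)$, the same
argument gives, for every $K$,
\begin{equation}\label{wS}
|x|\,|g_K(x)|\lesssim K^{1/2}\|g_K\|_{H^2_Z}.
\end{equation}

\subsection{Linear estimates}
\begin{lemma}\label{lem-lin}
Let $\lambda\in\{\lambda_i,\lambda_e,\lem\}$. Then
\begin{equation}\label{LED}
\|e^{it\lambda}f\|_{\nL}\lesssim\|(\lambda')^{-1/2}f\|_{L^2}.
\end{equation}
Let $\psi$ have spectrum in $K/2\leq k\leq2K$ and solve
$(\partial_t-i\lambda)\psi=g_1+g_2$. With
$M_m=\|\psi(0)\|_{H_Z^m}+\|g_1\|_{\nS,m}+c_K^{-1/2}\|g_2\|_{\nL^*,m}$,
one has
\begin{align}
\|\psi\|_{\nE,m}+c_K^{1/2}\|\psi\|_{\nL,m}&\lesssim\langle K\rangle^{2\delta}M_m,\label{blk1}\\
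\|\jx^\gamma\psi\|_{\nD,m}&\lesssim(K^{1/3}+K^{4/3})\,\Gamma_K^{1/2}c_K^{-1/2}M_{m+3}.\label{blk2}
\end{align}
\end{lemma}

\begin{proof}
Plancherel's theorem in $t$ and the trace estimate \cite{AH}
$$\int_{|x|\leq R}\Big|\int_{S^2}e^{ikx\cdot e}h(e)\,de\Big|^2dx
\lesssim Rk^{-2}\|h\|^2_{L^2(S^2)}$$
give
\begin{equation}\label{H1}
\|e^{it\lambda}f\|_{L^2L^2(|x|\leq R)}\lesssim R^{1/2}\|(\lambda')^{-1/2}f\|_{L^2}.
\end{equation}
Summing over dyadic $R$ proves (\ref{LED}). For the other estimates we
first work at unit frequency, with $\varphi=\varphi_K$ in place of
$\lambda$ and $\Gamma=\Gamma_K$.

\emph{Step 1.} If $f$ has spectrum in $1/2\leq k\leq2$ and $R\geq1$,
then
\begin{equation}\label{H2}
\|e^{it\varphi}f\|_{L^2L^\infty(R\leq\jx\leq2R)}
\lesssim\Gamma^{1/2}R^{-(1+\beta_0)/2}\sum_{|\alpha|\leq3}\|\Omega^\alpha f\|_{L^2}.
\end{equation}
For $R\lesssim1$ this follows from (\ref{H1}) and Sobolev's inequality.
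Otherwise expand $\hat f$ in spherical harmonics, and let $a(r)$ be a
coefficient of degree $\ell$. By the Funk-Hecke formula, the
corresponding coefficient of $e^{it\varphi}f$ at radius $\varrho$ is a
constant times
$\int e^{it\varphi(r)}a(r)r^2\int_{-1}^1e^{i\varrho rz}L_\ell(z)\,dz\,dr$,
where $L_\ell$ is the Legendre polynomial. Integration by parts in $z$
turns this into
$$\frac1{i\varrho}\int e^{it\varphi(r)}
\big(e^{i\varrho r}-(-1)^\ell e^{-i\varrho r}-e_\ell(\varrho r)\big)a(r)\,r\,dr,
\qquad e_\ell(y)=\int_{-1}^1e^{iyz}L_\ell'(z)\,dz .$$
We have
$\|e_\ell\|_{H^1(\R)}\lesssim\|L_\ell'\|_{L^2(-1,1)}=\sqrt{\ell(\ell+1)}$.
By Sobolev's inequality in $\varrho$ and Plancherel's theorem in $t$,
the integral containing $e_\ell$ is therefore
$O((1+\ell)\|a\|_{L^2})$ in $L^2_tL^\infty_\varrho$.

For the other two integrals we use $TT^*$ on $\varrho\leq2R$. The
kernel is the integral in (\ref{vdc}) with $|y|\leq4R$. It is
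$O(\Gamma|t|^{-\beta_0})$, and it is $O(t^{-2})$ for $|t|\geq CR$
because $\varphi'\approx1$. Its $L^1_tL^\infty_y$ norm is thus
$O(\Gamma R^{1-\beta_0})$. Hence the coefficient is bounded in
$L^2_tL^\infty(\varrho\approx R)$ by
$C\Gamma^{1/2}R^{-(1+\beta_0)/2}(1+\ell)\|a\|_{L^2}$. The embedding
$H^2(S^2)\subset L^\infty(S^2)$ gives (\ref{H2}).

\emph{Step 2.} The data and $g_1$ are handled by (\ref{H1}), (\ref{H2})
and Minkowski's inequality. The $\nE$ bound for $g_2$ is the adjoint of
(\ref{LED}). For the remaining bounds we insert a smooth frequency
cutoff in the Duhamel integral, and decompose $g_2$ into pieces $g$
supported in $R'\leq\jx\leq2R'$. We use the dyadic decomposition of
Christ and Kiselev \cite{CK}.

Let $Y$ be the spatial norm in (\ref{H1}) or (\ref{H2}), and $C_Y$ the
corresponding constant. If an interval $I'$ lies to the left of $I$,
the adjoint of (\ref{H1}) shows that $g|_{I'}$ contributes at most
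$CC_YR'^{1/2}\|g\|_{L^2(I';L^2)}$ to the $L^2(I;Y)$ norm. In the case
of (\ref{H2}) the norm of $g$ includes three rotations.

Divide the time axis into intervals of length $2^J\approx C(R+R')$. For
nonadjacent intervals the kernel of the propagator is
$O(|t-t'|^{-10})$ by nonstationary phase. Their total contribution is
$O((R+R')^{-6}\|g\|_{L^2L^2})$. Adjacent intervals are covered by the
bound above. Each diagonal triangle $\{t'<t\}$ is the union of $J$
generations of rectangles $I\times I'$, with disjoint sides within a
generation, and of triangles of unit size. On the latter Minkowski's
inequality applies. The total is therefore at most
$CJC_YR'^{1/2}\|g\|_{L^2L^2}$. As $J\lesssim\log(2+R+R')$ and
$2\gamma<\beta_0/2$, we can sum over $R$ and $R'$. This proves
(\ref{blk1})--(\ref{blk2}) with $K$ and $c_K$ replaced by $1$.

\emph{Step 3.} At unit frequency, the $L^2$ norms with weights
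$\jx^{\pm(1/2+\delta)}$ and $|x|^{\pm(1/2+\delta)}$ are equivalent. We
apply Step 2 to $\psi(t/(Kc_K),x/K)$ and scale back. This gives
(\ref{blk1}). It gives (\ref{blk2}) with the factor
$K\max\{1,K^{-1}\}^{1/2+2\gamma}\langle K\rangle^\delta$, which is at
most $C(K^{1/3}+K^{4/3})$.
\end{proof}

The next lemma will provide the spatial decay of the ion wave.

\begin{lemma}\label{lem-pt}
For $t\in\R$ and $T\geq1$,
\begin{align}
\sum_K\|\jx^{1+\beta}e^{it\lambda_i}f_K\|_{L^\infty}&\lesssim\|\jx^{\gamma_1}f\|_{H_Z^5},\label{pt1}\\
\sum_K\|\mathbf 1_{t\geq T}\,e^{it\lambda_i}f_K\|_{\nD}&\lesssim T^{-\gamma_1/4}\|\jx^{\gamma_1}f\|_{H_Z^5}.\label{pt2}
\end{align}
\end{lemma}

\begin{proof}
Let the norm on the right be $1$. For bounded $|x|$, (\ref{pt1}) is
Bernstein's inequality. For $|x|\approx R\gg1$, split $f=f'+f''$ by a
smooth radial cutoff at radius $R^{\beta_0/3}$. By (\ref{wS}), the
outer part $f''$ contributes $O(R^{-1-\beta})$.

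The kernel of $e^{it\lambda_i}P_K$ at a point $|z|\approx R$ is
$K^2|z|^{-1}$ times integrals as in (\ref{vdc}), with $(t,y)$ replaced
by $(Kc_Kt,\pm K|z|)$. These are $O(\Gamma_K(KR)^{-\beta_0})$, by
(\ref{vdc}) if $|t|\gtrsim R$ and by nonstationary phase otherwise.
Also $\|(f',\Delta^2f')\|_{L^1}\lesssim R^{\beta_0/2}$. Using $f'$ for
$K\leq1$ and $\Delta^2f'$ for $K>1$, we get the contribution
$O(R^{-1-\beta_0/2})$. This proves (\ref{pt1}).

For (\ref{pt2}) we may assume $T$ large, and we cut $f$ at radius
$T^{1/4}$. By (\ref{blk2}), the outer part contributes
$O(T^{-\gamma_1/4})$, and the region $|x|\geq T^{1/4}$ contributes
$O(T^{-\gamma/4})$. In what remains the kernel is $O(K^3(Kt)^{-2})$ by
nonstationary phase. Using $\Delta f'$ for $K>1$, this contributes
$O(T^{-3/2}T^{3/8}T^{1/4})$.
\end{proof}

\subsection{Product estimates}
For $m\in\{N-1,N\}$, we denote by $\|f\odot h\|_Y$ the sum of
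$\|Z^\alpha f\,Z^{\alpha'}h\|_Y$ over $|\alpha|,|\alpha'|\leq m$ with
$|\alpha|+|\alpha'|\leq m+1$. Weights are placed in front of the
product, and $m=N$ unless stated otherwise. This sum dominates
$\|fh\|_{Y,m}$. Since $m\geq12$, one factor always has order at most
$m-6$. In the next lemma $v,v'\in\nE$.

\begin{lemma}\label{lem-prod}
For $m\in\{N-1,N\}$,
\begin{equation}\label{p1}
\|\jx^{\gamma/2}f\odot h\|_{\nS}\lesssim\|f\|_{\nF_m}\|h\|_{\nF_m}.
\end{equation}
For $K\leq K_1\leq1$,
\begin{gather}
\|\jx^{\gamma_1}f\odot v\|_{\nS}\lesssim\|f\|_{\nF}\|\nabla v\|_{\nG},\qquad
\|\jx^{\frac12+\delta}v\|_{L^2L^\infty}\lesssim\|\nabla v\|_{\nG},\label{p2}\\
\|P_K(fv)\|_{\nS,N}\lesssim K^{\gamma/8}\|f\|_{\nG}\|\nabla v\|_{\nG},\label{p3}\\
\|P_K\nabla(v\cdot v')\|_{\nS,N}\lesssim K^{\frac12+\eta}\|\nabla v\|_{\nG}\|\nabla v'\|_{\nG},\label{p4}\\
\|V\odot f\|_{\nL^*}\lesssim\|V\|_{\nV}\|f\|_{\nF},\qquad
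\|V\odot v\|_{\nL^*}\lesssim\|V\|_{\nV}\|\nabla v\|_{\nG},\label{p5}\\
\|P_K(Vv_{\leq K_1})\|_{\nL^*,N}\lesssim K^{\frac12-3\zeta}(K_1^{1/2}+\mu)\|V\|_{\nV}\|\nabla v\|_{\nG},\label{p6}\\
\|P_K(Vv)\|_{\nL^*,N}\lesssim K^{\frac12-3\zeta}\|V\|_{\nV}\|\nabla v\|_{\nG}.\label{p7}
\end{gather}
\end{lemma}

\begin{proof}
Placing the factor of lower order in a weighted $L^\infty_x$ norm gives
(\ref{p1}) and
\begin{equation}\label{Vplus}
\|\jx^{\frac12+\beta-\delta}V\odot f\|_{L^2L^2}\lesssim\|V\|_{\nV}\|f\|_{\nF}.
\end{equation}
Normalize $\|\nabla v\|_{\nG}=\|\nabla v'\|_{\nG}=1$. For $K\leq1$ we
then have
$$\|v_K\|_{\nL,N}\lesssim K^{-\frac12+\eta},\qquad
\|v_K\|_{\nF}+\|v_{>K}\|_{\nF}\lesssim K^{-1}.$$
Apply the first inequality of (\ref{Tr}) with $a=\frac12+\delta$ to
$Z^{\alpha'}v_K$, and Sobolev's inequality on $S^2$ to the factor of
lower order. This gives
\begin{gather*}
\|\jx^{-2\delta}f\odot v_K\|_{\nS}\lesssim K^\eta\|f\|_{\nL,N},\qquad
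\|\jx^{\frac12-\delta}V\odot v_K\|_{L^2L^2}\lesssim K^\eta\|V\|_{\nE,N},\\
\|\jx^{\frac12-\delta}v_K\|_{L^2L^\infty}\lesssim K^\eta .
\end{gather*}
We interpolate these with (\ref{p1}), (\ref{Vplus}) and
$\|v_K\|_{\nD}\lesssim K^{-1}$, giving the latter bounds the weight
$\zeta$. By the choice of $\gamma_1$ and $\delta$,
\begin{align}
\|\jx^{\gamma_1}f\odot v_K\|_{\nS}&\lesssim K^{\eta-2\zeta}\|f\|_{\nL,N}^{1-\zeta}\|f\|_{\nF}^\zeta,\label{i1}\\
\|V\odot v_K\|_{\nL^*}&\lesssim K^{\eta-2\zeta}\|V\|_{\nE,N}^{1-\zeta}\|V\|_{\nV}^\zeta,\label{i2}
\end{align}
and $\|\jx^{1/2+\delta}v_K\|_{L^2L^\infty}\lesssim K^{\eta-2\zeta}$.
Summing over $K\leq1$ and adding $v_{>1}$ proves (\ref{p2}) and
(\ref{p5}).

For (\ref{p3}) let $\|f\|_{\nG}=1$ and take a dyadic
$K_1\approx K^{\gamma/4}$ in $[K,1]$. By (\ref{B}) and (\ref{p1}),
$v_{>K_1}$ contributes $O(K^{\gamma/2}K_1^{-1})$. In
$P_K(fv_{\leq K_1})$ we may replace $f$ by $f_{\leq8K_1}$. Then
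(\ref{i1}) gives $O(K_1^{1/2+2\eta-3\zeta})$. Both are
$O(K^{\gamma/8})$.

For (\ref{p4}), group the terms of $v\cdot v'$ by the larger frequency
$K'$. Only $K'\gtrsim K$ contributes. By (\ref{i1}), a group with
$K'\leq1$ is $O(K'^{-1/2+2\eta-3\zeta})$ in $\|\cdot\|_{\nS,N}$. By
(\ref{p2}), the groups with $K'>1$ have sum $O(1)$. The gradient
supplies a factor $K$, and (\ref{p4}) follows.

Finally let $\|V\|_{\nV}=1$. In $P_K(Vv_{\leq K})$ we may replace $V$
by $V_{\leq8K}$, and (\ref{i2}) gives
$O(K^{1/2-3\zeta}(K^{1/2}+\mu))$. For $K<K'\leq1$ we may replace $V$ by
$V_{\leq8K'}$ in $P_K(Vv_{K'})$. The second inequality of (\ref{Tr})
with $a=\frac12-\delta$, and Sobolev's inequality on $S^2$, give
$$\|\jx^{\frac12-\delta}P_K(Vv_{K'})\|_{L^2L^2,N}
\lesssim K^{\frac12}\|V_{\leq8K'}\|_{\nE,N}\|v_{K'}\|_{\nL,N}
\lesssim K^{\frac12}K'^{\eta}(K'^{1/2}+\mu).$$
With the weight $\jx^{1/2+\beta-\delta}$ the same quantity is
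$O(K^{-1})$, by (\ref{Vplus}). Interpolation gives the bound
$K^{1/2-3\zeta}K'^\eta(K'^{1/2}+\mu)$ in $\|\cdot\|_{\nL^*,N}$, and
summation gives (\ref{p6}). The same argument applies to $v_{>1}$, with
$K'=1$ in the bounds, and gives (\ref{p7}).
\end{proof}

\subsection{A quasilinear local energy estimate}
The following lemma recovers the derivative lost in Duhamel's formula.
Let $(h,\mathfrak m)$ be either $(1,1+\mu^2b)$ or $(\theta,1-b)$. Then
$hk^2+\mathfrak m$ equals $\lambda_e^2$ or $\lambda_i^2$, respectively.
The value $\mu=0$ is allowed. Write
$|||f|||=\|f\|_{\nE}+\|f\|_{\nL}$.

\begin{lemma}\label{lem-mor}
Let $(r,d)\in\mathcal C([0,T];H^1\times L^2)$ be real and solve
\begin{equation}\label{rd}
(\partial_t+z\cdot\nabla)r+(1+a)d=F,\qquad
(\partial_t+z\cdot\nabla)d+h\Delta r-\mathfrak mr=G,
\end{equation}
with $z,a$ bounded and Lipschitz and $|a|\leq1/2$. Suppose that
$\Theta=|z|+|\nabla z|+|a|+|\nabla a|+|(\partial_t+z\cdot\nabla)a|$
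satisfies $\|\Theta f\|_{\nN}\leq\iota|||f|||$ for all $f$, with
$\iota$ small enough. Then
$$|||(\nabla r,d)|||\lesssim\|(r,\nabla r,d)(0)\|_{L^2}+|||r|||+\|(F,\nabla F,G)\|_{\nN}.$$
\end{lemma}

The hypothesis holds if $\Theta$ is bounded by a sum of functions that
are small in $\jx^{-1/2-\delta}L^2L^\infty$, in
$\jx^{-1-2\delta}L^\infty L^\infty$ or in $L^1L^\infty$.

\begin{proof}
The computations below are justified by Friedrichs mollifiers. Let
$y=|r|+|\nabla r|+|d|$. We call a term an \emph{error} if its time
integral is $O((\iota|||y|||+\|(F,\nabla F,G)\|_{\nN})|||y|||)$. For
example, $\int\Theta y^2$ is an error.

Consider the energy
$\frac12\int\big(h|\nabla r|^2+(1+a)d^2+r\,\mathfrak mr\big)$, and note
that $\mathfrak m\geq0$. In its derivative the terms
$(1+a)d\,\mathfrak mr$ cancel. The other principal terms are
$-h\int(1+a)\dv(d\nabla r)$ and the transport terms, which are errors
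after integration by parts. This bounds $\|(\nabla r,d)\|_{\nE}^2$ by
the data and errors.

Let $\chi=\jx^{-1-2\delta}$ and $\phi=\jx-\jx^{1-2\delta}$. Then
$\nabla\phi$ and its derivatives are bounded,
$\nabla^2\phi\geq2\delta(1-2\delta)\chi I$ and
$|\Delta^2\phi|\lesssim\chi$. The operator
$X=\nabla\phi\cdot\nabla+\frac12\Delta\phi$ is antisymmetric, and
$$\int(-\Delta f)Xf=\int\nabla^2\phi(\nabla f,\nabla f)-\frac14\int\Delta^2\phi\,f^2 .$$
For a small $c_0>0$ set
$$M=\int d\,Xr+\mu^2\int(bd)\,X(br)-c_0\int\chi\,dr .$$

First take $z=a=F=G=0$. By (\ref{id}) and the antisymmetry of $X$, the
derivative of the first two terms is
$$h\int(-\Delta r)Xr+h'\int(-\Delta br)X(br),$$
where $h'=\mu^4\theta$ in the first case and $h'=1$ in the second.
Indeed, the remaining terms are multiples of
$\int(br)Xr+\int rX(br)=0$; this is the purpose of the second term in
$M$. The derivative of the last term is
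$c_0\int\chi(d^2-h|\nabla r|^2)$, up to $O(\int\chi(r^2+(br)^2))$.
Hence
$$M'\geq c\int\chi(|\nabla r|^2+d^2)-C\int\chi(r^2+(br)^2).$$

In general there are additional terms, and they are all errors. In
$\int dXr$, the terms $-\int(z\cdot\nabla d)\nabla\phi\cdot\nabla r$
and $-\int d\,\nabla\phi\cdot\nabla(z\cdot\nabla r)$ cancel after
integration by parts, up to $O(\int\Theta y^2)$. The term
$\int d\,\nabla\phi\cdot\nabla(ad)$ and the lower order terms
containing $z\cdot\nabla d$ are also $O(\int\Theta y^2)$ after
integration by parts. In the second term of $M$ we write
$z\cdot\nabla d=\dv(zd)-d\dv z$, and use that $b$ and $b\nabla$ are
Mikhlin operators.

Since $|M|\lesssim\|y\|_{L^2}^2$, we have bounded $|||y|||^2$ by
$\|y(0)\|_{L^2}^2+|||r|||^2$ and errors. The lemma follows when $\iota$
is small.
\end{proof}

\section{The proofs of main results}\label{sec3}
\subsection{Reformulation and local existence}
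Put $n=n_e-1$, $v=\mu u_e$, $\rho=n_i-1$, $u=u_i$ and $s=t/\mu$. By
(\ref{con}), $A:=\cP v$ satisfies $\nabla\times A=\varepsilon B$ and
$\cP u=-\mu A$. The fluid equations become
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
\partial_sn+\dv(v+nv)=0,&\partial_sv+\nabla(n+\frac12|v|^2)=-E,\\[1mm]
\partial_t\rho+\dv(u+\rho u)=0,\quad&\partial_tu+\nabla(\theta\rho+\frac12|u|^2)=E .
\end{array}\right.
\end{equation}
We introduce slow variables $(\sigma,w)$ and fast variables $(\nu,q)$
by
$$\sigma=\rho+\mu^2bn,\quad w=\cQ(u+\mu bv),\qquad
\nu=n-b\rho,\quad q=\cQ(v-\mu bu).$$
With $j=(1+\mu^2b^2)^{-1}$, the inverse relations are
\begin{equation}\label{inv}
\begin{array}{ll}
n=V+j\nu,\quad V:=jb\sigma,\qquad&v=v^f+\mu jbw,\quad v^f:=jq+A,\\[1mm]
\rho=j(\sigma-\mu^2b\nu),&u=jw-\mu(jbq+A).
\end{array}
\end{equation}
Using $\cQ E=\nabla\Delta^{-1}(\rho-n)$ and (\ref{id}), we find
\begin{gather}
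\partial_t\sigma+\dv w=-\dv(\rho u+\mu b(nv)),\qquad
\partial_tw+p^2\nabla\sigma=-\tfrac12\nabla(|u|^2+b|v|^2),\label{slow}\\
\partial_s\nu+\dv q=-\dv(nv-\mu b(\rho u)),\qquad
\partial_sq+\lambda_e^2k^{-2}\nabla\nu=-\nabla H,\label{fast}
\end{gather}
where $H=\frac12(|v|^2-\mu^2b|u|^2)$. Maxwell's equations give
$\partial_sA=-\cP E$ and
$\partial_s\cP E=\lem^2A+\cP(nv-\mu\rho u)$.

Define
$$\Phi=p\sigma+ik^{-1}\dv w,\qquad
U=q+A+i\big(\lambda_ek^{-2}\nabla\nu+\lem^{-1}\cP E\big),$$
and let $\cL=\lambda_e\cQ+\lem\cP$ and
$\cK=\lambda_e\cQ+\lem^{-1}\cP$. Then
\begin{align}
(\partial_t-i\lambda_i)\Phi&=S_i:=-p\dv(\rho u+\mu b(nv))+\tfrac i2k(|u|^2+b|v|^2),\label{Phi}\\
(\partial_s-i\cL)U&=S:=S_1+i\cK(Vv^f),\label{U}
\end{align}
where
$$S_1=-\nabla H+i\cK(nv-Vv^f)-i\mu(\lambda_eb\cQ+\lem^{-1}\cP)(\rho u).$$
We have $\nu=-\dv E+(1-b)\rho$ and $1-b=O(k^2)$. Hence $W$ and
$(\Phi,\cQ U,\lem\cP U)$ are obtained from each other by Mikhlin
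operators. Their $X^N$ norms are uniformly equivalent, and so are their
$Y^N$ norms.

For fixed $(\mu,\varepsilon)$, (\ref{EM}) is a symmetrizable hyperbolic
system which propagates (\ref{con}); see \cite[Section 2]{GIP}. The
theory of Kato and Majda \cite{K,M} gives a unique maximal solution in
$\mathcal C([0,T_*);H^{N+1})$. It continues as long as its $H^3$ norm
is bounded and the densities stay bounded below. Commuting the
equations with rotations and with $\jx$ shows, in the usual way, that
$W\in\mathcal C([0,T_*);Y^N)$.

\subsection{Uniform \textit{a priori} estimate and global existence}
Space-time norms are taken in the electron time $s\in[0,T/\mu]$ unless
we say otherwise. Passing to the ion time multiplies $L^2$ norms in
time by $\mu^{1/2}$, and $L^1$ norms by $\mu$. For $T<T_*$ set
$$\cS=\cS(T)=\|W\|_{L^\infty X^N}+\|\nabla U\|_{\nG}
+\mu^{1/2}\|(\Phi,\nabla\Phi)\|_{\nG}+\|\Phi\|_{\nV}.$$

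\begin{proposition}\label{prop}
There is $\delta_1>0$, independent of $(\mu,\varepsilon,T)$, such that
$\cS\leq\delta_1$ implies $\cS\lesssim\cJ:=I_0+\cS^2$.
\end{proposition}

By (\ref{B}) and by (\ref{pt1}) at $t=0$, each spatial norm occurring
in $\cS$ is controlled by $\|W\|_{Y^N}$. Thus $\cS(T)$ is finite and
continuous, and $\cS(0)\lesssim I_0$. For small $\delta_0$, the
proposition and a continuity argument give $\cS(T)\lesssim I_0$ for all
$T<T_*$, and therefore $T_*=\infty$.

By (\ref{inv}) and $\nu=-\lambda_e^{-1}\dv\operatorname{Im}U$,
\begin{equation}\label{sizes}
\begin{array}{c}
\|(\nu,\nabla\nu,\nabla q,\nabla A,\nabla v^f,\nabla v)\|_{\nG}
+\|(V,\nabla V,\nabla^2V)\|_{\nV}\lesssim\cS,\\[1mm]
\|(\sigma,\nabla\sigma,w,\nabla w,V,\nabla V,n,\nabla n,\rho,\nabla\rho,\nabla u)\|_{\nG}
\lesssim\mu^{-1/2}\cS .
\end{array}
\end{equation}
These bounds, (\ref{p2}) and the identity $n-b_0\rho=\nu+(b-b_0)\rho$
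give (\ref{main1})--(\ref{main2}). So Theorem \ref{thm1} follows from
Proposition \ref{prop}, which we prove in three lemmas. We assume
$\cS\leq\delta_1$ with $\delta_1$ small, and use (\ref{sizes}) freely.

\begin{lemma}[Ion waves]\label{lem-ion}
$\|\Phi\|_{L^\infty X^N}+\mu^{1/2}\|(\Phi,\nabla\Phi)\|_{\nG}+\|\Phi\|_{\nV}\lesssim\cJ$.
\end{lemma}

\begin{proof}
In this proof all norms are in the ion time. The quantities in the
first and second lines of (\ref{sizes}) then have $\nG$ norms
$O(\mu^{1/2}\cS)$ and $O(\cS)$, respectively. By (\ref{p1}) and
(\ref{p2}),
\begin{equation}\label{Si}
\|\jx^{\gamma_1}S_i\|_{\nS,N}\lesssim\cS^2,\qquad
\|P_KS_i\|_{\nS,N}\lesssim(K+\mu K^{\frac12+\eta})\cS^2\quad(K\leq1).
\end{equation}
For the second bound write $u=jw+u'$, so that
$|u|^2=jw\cdot(u+u')+|u'|^2$. The products $\rho u$, $nv$ and
$jw\cdot(u+u')$ are controlled by (\ref{p2}), and the derivative in
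front of them gives the factor $K$. The terms $|v|^2$ and $|u'|^2$ are
controlled by (\ref{p4}), with a factor at most $C\mu$.

Also $\|\Phi_K(0)\|_{H_Z^N}\lesssim KI_0$ by (\ref{B}). From
(\ref{Phi}), (\ref{LED}) and Minkowski's inequality we get
$$\|\Phi\|_{\nE,N}+\|\Phi\|_{\nL,N}\lesssim\cJ,\qquad
\|\Phi_K\|_{\nE,N}+\|\Phi_K\|_{\nL,N}\lesssim(K+\mu K^{\frac12+\eta})\cJ\quad(K\leq1).$$
By (\ref{blk2}),
$\sum_K\|(\Phi_K,\nabla\Phi_K)\|_{\nD,N-6}\lesssim\cJ$. Here three
rotations are spent in (\ref{blk2}), and three derivatives make the sum
over $K>1$ converge. By (\ref{pt1}) and (\ref{Si}),
$\sum_K\|\jx^{1+\beta}\Phi_K\|_{L^\infty L^\infty,N-6}\lesssim\cJ$.

It remains to bound $\nabla\sigma$ and $\dv w$ in $\|\cdot\|_{\nE,N}$
and $\|\cdot\|_{\nL,N}$. By (\ref{slow}), $(\sigma,\dv w)$ solves
(\ref{rd}) with $(h,\mathfrak m)=(\theta,1-b)$, $z=u$, $a=\rho$ and
\begin{align*}
F&=\mu^2u\cdot\nabla bn+\mu\rho\,b\dv v-\mu b\dv(nv),\\
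G&=\mu u\cdot\nabla b\dv v+\mu u\cdot\Delta A-|\nabla u|^2-\tfrac12b\Delta|v|^2 .
\end{align*}
Here $\Theta\lesssim|u|+|\nabla u|+|\rho|+|\nabla\rho|$, so
$\iota\lesssim\cS$ by (\ref{p2}).

Apply $Z^\alpha$ with $|\alpha|\leq N$. The commutators, and the
gradient of the commutator in the first equation, are sums of terms of
$f\odot u$ and $f\odot f'$, with
$f,f'\in\{\nabla\sigma,\nabla w,\rho,\nabla\rho,\nabla u\}$. By
(\ref{p1}) and (\ref{p2}) they are $O(\cS^2)$ in $\nS$. The same
estimates apply to $Z^\alpha(F,\nabla F,G)$, except for the term
$\mu u\cdot Z^\alpha\Delta A$. This one is $O(\cS^2)$ in $\nL^*$, by
(\ref{p2}) and $\|\Delta A\|_{\nE,N}\lesssim\cS$. Lemma \ref{lem-mor}
concludes the proof.
\end{proof}

The next lemma is the main step.

\begin{lemma}[Electron waves, low frequencies]\label{lem-low}
For $K\leq1$,
\begin{gather*}
\|(\cQ U_K,\lem\cP U_K)\|_{\nE,N}+K^{1/2}\|U_K\|_{\nL,N}\lesssim K^\eta\cJ,\\
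\|\nabla U_K\|_{\nD,N-6}\lesssim K^{1/2}\cJ .
\end{gather*}
\end{lemma}

\begin{proof}
We have $nv-Vv^f=(j\nu)v+\mu V\,jbw$. Lemma \ref{lem-prod} therefore
gives
\begin{equation}\label{S1}
\|S_1\|_{\nS,N}+\|\cK(Vv^f)\|_{\nL^*,N}\lesssim\cS^2,
\end{equation}
and
$\|P_K(\cQ S_1,\lem\cP S_1)\|_{\nS,N}\lesssim K^{\gamma/8}\cS^2$.
The initial values of $\cQ U_K$ and $\lem\cP U_K$ are $O(KI_0)$ in
$H_Z^N$.

We apply Lemma \ref{lem-lin} to $\cQ U_K$ with $\lambda=\lambda_e$, and
to $\lem\cP U_K$ with $\lambda=\lem$. In both cases $c_K\gtrsim K$, and
in the second $\Gamma_K^{1/2}\lesssim\lem(K)$. So the conclusion
follows if $M_N\lesssim K^\eta\cJ$. Only the source $P_K(Vv^f)$ has to
be considered.

\emph{Case 1: $\mu\geq K^{\gamma/8}$.} By (\ref{p3}),
$$\|P_K(Vv^f)\|_{\nS,N}\lesssim\mu^{-1/2}K^{\gamma/8}\cS^2\leq K^{\gamma/16}\cS^2 .$$

\emph{Case 2: the transversal part, when $\varepsilon\leq K^{1/10}$.}
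Here $c_K^{-1}=\varepsilon^2\lem(K)/K\lesssim K^{-4/5}$. By (\ref{p7}),
$$c_K^{-1/2}\|P_K(Vv^f)\|_{\nL^*,N}\lesssim K^{1/10-3\zeta}\cS^2 .$$

\emph{Case 3: $\mu<K^{\gamma/8}$, and either the longitudinal part, or
the transversal part with $\varepsilon>K^{1/10}$.} At frequency $K$,
the relevant symbol $\lambda$ satisfies $\lambda\approx1$, and
$(\lambda-\omega)P_K$ is $K^{9/5}$ times a Mikhlin operator. Choose a
dyadic $K_1\approx K^{\gamma/100}$ in $[K,1]$. Then
$\mu\lesssim K_1^{1/2}\approx K^{2\eta}$, and (\ref{p6}) gives
$$K^{-1/2}\|P_K(Vv^f_{\leq K_1})\|_{\nL^*,N}\lesssim K^{2\eta-3\zeta}\cS^2\leq K^\eta\cS^2 .$$

The part $v^f_{>K_1}$ does not oscillate at the frequency $\omega$, and
we remove it by a normal form. Note that
$v^f=\frac12(j\cQ+\cP)(U+\overline U)$. Put
$$T_\pm=\frac1{2i}(j\cQ+\cP)(\pm\cL-\omega)^{-1}P_{>K_1},\qquad
Y=T_+U+T_-\overline U .$$
We have $\lambda_e^2-\omega^2\approx k^2$ and
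$(\lem-\omega)^{-1}=\varepsilon^2(\lem+\omega)k^{-2}$. Hence
$K_1^2T_\pm$ are Mikhlin operators, and
$$\|Y\|_{\nE,N}\lesssim K_1^{-2}\cS,\qquad\|Y\|_{\nF}\lesssim K_1^{-3}\cS .$$
By (\ref{U}), $(\partial_s-i\omega)Y=v^f_{>K_1}+R$, where
$R=T_+S+T_-\overline S$. With $\mathcal M=i\cK P_K(VY)$ we obtain
\begin{equation}\label{NF}
(\partial_s-i\cL)(U_K-\mathcal M)=P_KS_1+i(\cL-\omega)\mathcal M
+i\cK P_K\big(Vv^f_{\leq K_1}-Y\partial_sV-VR\big).
\end{equation}
We project this identity by $\cQ$ or $\cP$, as appropriate, and
estimate the new terms.

By (\ref{p5}), $\|VY\|_{\nL^*,N}\lesssim K_1^{-3}\cS^2$. The term
$(\cL-\omega)\mathcal M$ thus contributes
$O(K^{-1/2}K^{9/5}K_1^{-3}\cS^2)$ to $M_N$.

By (\ref{S1}), $R$ is the sum of a term that is $O(K_1^{-2}\cS^2)$ in
$\|\cdot\|_{\nS,N}$ and a term of the same size in
$\|\cdot\|_{\nL^*,N}$. We place $V$ in $\|\cdot\|_{\nE,N}$ and use the
second inequality of (\ref{B}), with $a=0$ and with
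$a=\frac12+\delta$. Then $P_K(VR)$ contributes
$O((K^{3/2}+K^{-1/2}K^{1-\delta})K_1^{-2}\cS^3)$.

By (\ref{slow}),
$$\partial_sV=-\mu jb\dv w-\mu jb\dv(\rho u+\mu b(nv)).$$
The first term is $O(\mu^{1/2}\cS)$ in $\nF$. By (\ref{p1}), its
product with $Y$ is bounded in $\|\cdot\|_{\nS,N}$ by
$$C\mu^{1/2}K_1^{-3}\cS^2\lesssim K^{\gamma/16-3\gamma/100}\cS^2\leq K^\eta\cS^2 .$$
The second term is $O(\cS^2)$ in $\|\cdot\|_{\nS,N}$. By (\ref{B}), its
product with $Y$ contributes $O(K^{3/2}K_1^{-2}\cS^3)$.

Finally, (\ref{B}) gives
$\|\mathcal M\|_{\nE,N}\lesssim K^{3/2}K_1^{-2}\cS^2$, which also
controls $\mathcal M(0)$. The first inequality of (\ref{B}) and its
dual give $\|\mathcal M\|_{\nL,N}\lesssim KK_1^{-3}\cS^2$. From
(\ref{wS}) and Bernstein's inequality,
$\|\mathcal M\|_{\nD,N-6}\lesssim K^{1/2}K_1^{-3}\cS^2$.

Hence $M_N\lesssim K^\eta\cJ$ for the projection of $U_K-\mathcal M$,
and $\mathcal M$ itself satisfies the asserted bounds. The three cases
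cover both projections for all values of the parameters.
\end{proof}

\begin{lemma}[Electron waves, high frequencies]\label{lem-high}
$$\|(\cQ U,\lem\cP U)\|_{L^\infty X^N}+\|\nabla U\|_{\nG}\lesssim\cJ .$$
\end{lemma}

\begin{proof}
The frequencies $K\leq1$ are summed by Lemma \ref{lem-low}. The source
of $\lem\cP U$ is $i\cP(nv-\mu\rho u)$. By Lemma \ref{lem-prod}, this
source and its gradient are $O(\cS^2)$ in $\|\cdot\|_{\nN,N}$. As
$\lem'\gtrsim1$ for $k\geq1/2$, the adjoint of (\ref{LED}) gives
$\|\lem\cP U_{>1}\|_{L^\infty X^N}\lesssim\cJ$. By (\ref{blk1}),
$\|\nabla\cP U_K\|_{\nL,N}\lesssim K^{-1+2\delta}\cJ$ for $K>1$, which
is summable.

By (\ref{S1}) and (\ref{blk2}),
$\sum_{K>1}\|\nabla U_K\|_{\nD,N-6}\lesssim\cJ$, as in Lemma
\ref{lem-ion}. By (\ref{blk1}),
$\|\nu_K\|_{\nE,N}+\|\nu_K\|_{\nL,N}\lesssim K^{2\delta}\cJ$ for $K>1$.
So for every dyadic $K_*\geq1$,
\begin{equation}\label{abs}
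\|\nu\|_{\nE,N}+\|\nu\|_{\nL,N}\lesssim K_*\cJ
+K_*^{-1}\big(\|\nabla\nu\|_{\nE,N}+\|\nabla\nu\|_{\nL,N}\big).
\end{equation}

By (\ref{fast}), $(\nu,\dv q)$ solves (\ref{rd}) in the time $s$, with
$(h,\mathfrak m)=(1,1+\mu^2b)$, $z=v$, $a=n$ and
\begin{align*}
F&=-v\cdot\nabla b\rho-\mu n\,b\dv u+\mu b\dv(\rho u),\\
G&=-\mu v\cdot\nabla b\dv u-v\cdot\Delta A-|\nabla v|^2+\tfrac12\mu^2b\Delta|u|^2 .
\end{align*}
Here $\Theta\lesssim|v|+|\nabla v|+|n|+|\nabla n|$, with $n=V+j\nu$.
The part containing $V$ is $O(\cS\jx^{-1-\beta})$. The rest is $O(\cS)$
in $\jx^{-1/2-\delta}L^2L^\infty$. So $\iota\lesssim\cS$.

Apply $Z^\alpha$ with $|\alpha|\leq N$. The commutators, and the
gradient of the first one, are sums of terms of $f\odot v$,
$f\odot f'$, $V\odot f$ and $\nabla V\odot f$. Here $f$ and $f'$ are
images of $\nu,\nabla\nu,\nabla q,\nabla v$ under Mikhlin operators. By
(\ref{p1}), (\ref{p2}) and (\ref{p5}), these terms are $O(\cS^2)$ in
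$\nN$.

In $F$ we write $b\rho=V-\mu^2jb^2\nu$, and apply (\ref{p5}) to
$v\cdot\nabla V$ and its gradient. The term $v\cdot Z^\alpha\Delta A$
is $O(\cS^2)$ in $\nL^*$, as in Lemma \ref{lem-ion}. In every other
term of $Z^\alpha(F,\nabla F,G)$, each factor from the second line of
(\ref{sizes}) comes with at least a factor $\mu^{1/2}$. These terms are
$O(\cS^2)$ in $\nS$, by (\ref{p1}) and (\ref{p2}).

Lemma \ref{lem-mor} and (\ref{abs}), with $K_*$ a large constant, now
give
$$\|(\nu,\nabla\nu,\dv q)\|_{\nE,N}+\|(\nu,\nabla\nu,\dv q)\|_{\nL,N}\lesssim\cJ .$$
Since $\nabla\cQ U$ is obtained from $(\nu,\nabla\nu,\dv q)$ by Mikhlin
operators, the lemma follows.
\end{proof}

\noindent\textit{\underline{Proof of Proposition \ref{prop}.}}
Add the estimates of Lemmas \ref{lem-ion} and \ref{lem-high}, and use
the equivalence of the $X^N$ norms of $W$ and
$(\Phi,\cQ U,\lem\cP U)$. This also completes the proof of Theorem
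\ref{thm1}.

\subsection{Zero-electron-mass limit}
In this subsection all norms are in the ion time.

\medskip
\noindent\textit{\underline{Proof of Theorem \ref{thm2}.}}
\emph{Step 1: consistency.} By (\ref{slow}), the pair $(\sigma,w)$
solves
\begin{equation}\label{app}
\begin{array}{l}
\partial_t\sigma+\dv((1+\sigma)w)=R_1,\\[1mm]
\partial_tw+\nabla(p_0^2\sigma+\frac12|w|^2)=\nabla R_2-(p^2-p_0^2)\nabla\sigma,
\end{array}
\end{equation}
where
$$R_1=-\dv(\rho u-\sigma w)-\mu b\dv(nv),\qquad
R_2=-\tfrac12\big((u-w)\cdot(u+w)+b|v|^2\big).$$
We have $\rho-\sigma=-\mu^2bn$ and $u-w=-\mu(b\cQ v+A)$. Hence
(\ref{sizes}), (\ref{p1}), (\ref{p2}) and Lemma \ref{lem-disp} give
\begin{equation}\label{res}
\|(R_1,\nabla R_2)\|_{\nS,N}\lesssim\mu I_0^2,\qquad
\|(p^2-p_0^2)\nabla\sigma\|_{\nE,N}\lesssim\mu^2I_0,
\end{equation}
and $\|(\rho-\sigma,u-w)\|_{L^\infty X^N}\lesssim\mu I_0$.

\emph{Step 2: stability.} Let $(\sigma',w')$ be the slow part of a
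second solution, with parameters $(\mu',\varepsilon')$ and data of size
$O(I_0)$. Put $(\tilde\sigma,\tilde w)=(\sigma-\sigma',w-w')$ and
$m=N-1$. On $[0,T]$ let
\begin{align*}
\mathcal D&=\|(\tilde\sigma,\tilde w)\|_{L^\infty X^m}
+\|(\tilde\sigma,\nabla\tilde\sigma,\tilde w,\nabla\tilde w)\|_{\nF_m},\\
\mathcal R&=\|(\tilde\sigma,\tilde w)(0)\|_{X^m}+I_0\big(\mu+\mu'+(\mu^2+\mu'^2)T\big).
\end{align*}
We claim that $\mathcal D\lesssim\mathcal R$.

By (\ref{app}), (\ref{res}) and (\ref{p1}), the function
$p_0\tilde\sigma+ik^{-1}\dv\tilde w$ solves the linear equation with
symbol $kp_0$, with a source that is $O(\mathcal R+I_0\mathcal D)$ in
$\|\cdot\|_{\nS,m}$. By (\ref{LED}) and (\ref{blk2}) with $\mu=0$, all
parts of $\mathcal D$ are $O(\mathcal R+I_0\mathcal D)$, except
possibly the top order $\nE$ and $\nL$ norms.

For these, $(\tilde\sigma,\dv\tilde w)$ solves (\ref{rd}) with
$(h,\mathfrak m)=(\theta,1-b_0)$, $z=w$ and $a=\sigma$. Apart from the
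residuals in (\ref{res}), the sources are
$$F=-\tilde w\cdot\nabla\sigma'-\tilde\sigma\dv w',\qquad
G=-\tilde w\cdot\nabla\dv w'-\nabla\tilde w:\nabla(w+w').$$
We have $\iota\lesssim I_0$, since $R_1$ is $O(I_0^2)$ in
$L^1L^\infty$. The $\nF_m$ norms of $\nabla^2(\sigma',w')$ are
controlled by the $\nF_N$ norms of $\nabla(\sigma',w')$. So by
(\ref{p1}), the sources and commutators of order $m$ are
$O(\mathcal R+I_0\mathcal D)$ in $\nS$. Lemma \ref{lem-mor} gives
$\mathcal D\lesssim\mathcal R+I_0\mathcal D$, and the claim follows.

Now take for the second solution the one with $\varepsilon'=1$ and data
$$n_e'=n_i'=n_i(0),\qquad u_i'=\cQ u_i(0),\qquad u_e'=E'=B'=0 .$$
These data satisfy (\ref{con}) and have size $O(I_0)$. The claim,
applied to two members of this family, shows that $(\sigma',w')$
converges in $\mathcal C([0,T];X^m)$ as $\mu'\to0$, for every $T$. The
limit $(\rho^0,u^0)$ is bounded in $X^N$ and solves (\ref{ion}) with
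the required data. It is unique by the $L^2$ energy estimate. Letting
$\mu'\to0$ in the claim proves (\ref{lim1}).

\emph{Step 3: uniform decay.} On the whole half-line set
$$\mathcal T(T)=\sum_K\|\mathbf 1_{t\geq T}\Phi_K\|_{\nD,N-7}\lesssim I_0 .$$
By (\ref{res}),
$S_i=-p\dv(\sigma w)+\frac i2k|w|^2+O(\mu I_0^2)$ in
$\|\cdot\|_{\nS,N}$. In $N-2$ derivatives of the quadratic part, one
factor has order at most $(N-1)/2\leq N-7$. Placing it in $\nD$ gives
$$\|\mathbf 1_{t\geq T}S_i\|_{\nS,N-2}\lesssim I_0\mathcal T(T)+\mu I_0^2 .$$

We split Duhamel's formula for (\ref{Phi}) at time $T\geq1$. For the
data and the earlier times we use (\ref{pt2}) and (\ref{Si}). For the
later times we use (\ref{blk2}). This gives
$$\mathcal T(2T)\leq CI_0T^{-\gamma_1/4}+CI_0\mathcal T(T)+C\mu I_0 .$$
If $CI_0\leq1/4$, iteration yields
$\mathcal T(T)\lesssim I_0(T^{-\gamma_1/4}+\mu)$.

By (\ref{slow}), $\partial_t(\sigma,w)$ is $O(I_0)$ in $W^{1,\infty}$.
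Averaging over $[t,t+\ell]$ gives
$\|(\sigma,w)(t)\|_{W^{1,\infty}}\lesssim\ell^{-1/2}\mathcal T(t)+\ell I_0$.
Optimizing in $\ell$,
$$\|(\sigma,w)(t)\|_{W^{1,\infty}}\lesssim I_0(t^{-\gamma_1/4}+\mu)^{2/3},\qquad t\geq1 .$$
Applied to $(\sigma',w')$ with $\mu'\to0$, this gives
$\|(\rho^0,u^0)(t)\|_{W^{1,\infty}}\lesssim I_0t^{-\gamma_1/6}$. We use
(\ref{lim1}) for $t\leq1/\mu$, and these two decay estimates for
$t\geq1/\mu$. This proves (\ref{lim2}) with $\kappa=\gamma_1/6$.

\subsection{Non-relativistic limit}
Here $\mu$ is fixed, and constants may depend on it.

\medskip
\noindent\textit{\underline{Proof of Corollary \ref{cor}.}}
Since $\nabla\times A=\varepsilon B$ and $\dv A=0$, (\ref{main1}) gives
$$\|A\|_{W^{1,\infty}}\lesssim\|\nabla A\|_{H^2}\lesssim\varepsilon\delta_0$$
for all times. Substitute $v=\cQ v+A$ and $u=\cQ u-\mu A$ in
(\ref{sys}) and in $\partial_s\cQ E=\cQ(v+nv-\mu u-\mu\rho u)$. We find
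that $(n,\cQ v,\rho,\cQ u,\cQ E)$ solves the two-fluid Euler-Poisson
equations up to an error that is $O(\varepsilon)$ in $L^2$.

These equations form a symmetrizable hyperbolic system with a nonlocal
term of order zero. By the $L^2$ energy estimate and Gronwall's
inequality, the family is Cauchy in $\mathcal C([0,T];L^2)$ as
$\varepsilon\to0$. Interpolation with (\ref{main1}) gives convergence
in $\mathcal C([0,T];H^N)$. The limit is a global classical solution,
and it inherits (\ref{main1})--(\ref{main2}) by lower semicontinuity.

\end{document}
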